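\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Universality of characteristic flows]{Universality of characteristic flows near an arbitrary hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed connected orientable hypersurface in a symplectic manifold of dimension $2n\geq4$ can be given, by a $C^0$-small smooth isotopy, the first return map of any prescribed closed Hamiltonian manifold of the same dimension. The two maps agree away from finitely many hypersurfaces in the section. We deduce that every such hypersurface is $C^0$-close to a smooth one with exactly three ergodic invariant probability measures, exactly two minimal sets, and zero topological entropy. When $2n=4$, the new hypersurface has exactly two closed characteristics.
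\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At the 1998 ICM, Herman \cite{He1} asked whether the characteristic flow on a compact hypersurface in $\R^{2n}$ can be minimal, and whether it can be Anosov. Both questions ask how much of the dynamics is dictated by the ambient symplectic manifold when no contact condition is imposed. Fish and Hofer developed exhaustive Gromov compactness \cite{FH1} in order to use pseudoholomorphic curves in this generality, and with it they ruled out minimal flows in $\R^4$; see \cite{FH2}. Work on the general problem has followed two lines.

The first line establishes rigidity. In $\R^4$, Prasad \cite{Pr} showed that the proper compact invariant sets have dense union. Following Taubes \cite{Ta}, Ginzburg and Niche \cite{GN} showed that a compact hypersurface in $\R^{2n}$, $n\ge 2$, carries at least two ergodic measures. Much more is true under the contact condition. Topology can force positive entropy \cite{MS}. In dimension three, positive entropy generically survives $C^0$-small changes of the contact form \cite{ADMP}, and a Reeb flow with exactly two closed orbits can live only on a lens space \cite{CGHHL}. One would like to know whether any of this extends to arbitrary hypersurfaces.

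The second line produces examples, mostly by means of Wilson's plugs \cite{Wi}. Ginzburg \cite{Gi1,Gi2}, Herman \cite{He2} and Kerman \cite{Ke} remove closed characteristics by $C^0$-small isotopies when $2n\geq6$, and Ginzburg and G\"urel \cite{GG} do so in class $C^2$ when $2n=4$; see also Cieliebak \cite{Ci}. A Hamiltonian plug traps only a null set, so these results start from a flow with finitely many closed orbits. Ginzburg's survey \cite{Gi3} notes how few such hypersurfaces in $\R^{2n}$ were known. G.~Kuperberg \cite{Ku} built volume preserving flows with finitely many closed orbits on all closed three-manifolds, but by surgery on $\T^3$ and without control of an embedding.

Here we use plugs to change the orbits which are \emph{not} trapped, and we show that this gives complete freedom. Let $Y$ be a closed connected orientable hypersurface in any symplectic manifold of dimension at least four. Let $Z$ be any closed manifold of the same dimension with a Hamiltonian structure. No relation between $Y$ and $Z$ is assumed. Our main result, Theorem \ref{THM_universal}, moves $Y$ by a $C^0$-small isotopy to a smooth hypersurface which has the same first return map as $Z$, away from finitely many hypersurfaces in the section.

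Thus the unit cotangent bundle of a hyperbolic manifold is $C^0$-close to a hypersurface on which almost every orbit is closed. In the other direction, the round sphere in $\R^4$ is $C^0$-close to a hypersurface with the return map of an oriented Anosov flow, although no compact hypersurface in $\R^4$ carries such a flow \cite{Be}.

Starting from a linear flow on a torus, we can control every invariant measure. Theorem \ref{THM_three} shows that every $Y$ is $C^0$-close to a hypersurface with exactly three ergodic measures and exactly two minimal sets. Finite ergodicity of this kind is familiar from perturbations of periodic flows by the Anosov--Katok method \cite{FK}; here the initial flow is arbitrary. Consequently none of the three contact results quoted above extends. More generally, no argument that uses only the isotopy class and the $C^0$-position of a hypersurface can produce a third minimal set or a fourth ergodic measure. The flows of Theorem \ref{THM_three} are not minimal, and we do not know whether three measures can always be reduced to two.

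The proof of Theorem \ref{THM_universal} has three steps.
\begin{enumerate}
\item A first return map is piecewise symplectic. We define its index in an abelian group, and prove by a bordism argument that the index always vanishes. Hence any two return maps differ, after stabilization, by three-cycles and Hamiltonian diffeomorphisms.
\item Three-cycles and Hamiltonian diffeomorphisms are products of possibly discontinuous radial twists of balls.
\item Each twist is the holonomy of a smooth plug of arbitrarily small height.
\end{enumerate}
The index and the use of three-cycles are modelled on the theory of topological full groups, due to Matui \cite{Ma} and Nekrashevych \cite{Ne}; compare also \cite{KLMMS}. The plug in the third step is a relative of Kuperberg's twisted plug \cite{Ku}. We also rely on theorems of Banyaga \cite{Ba} and on an ampleness observation of McDuff \cite{Mc}.

\section{Preliminaries}

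In Section \ref{SEC_ham} we recall Hamiltonian manifolds and their sections. In Section \ref{SEC_piecewise} we introduce piecewise symplectic maps. The main results are stated in Section \ref{SEC_results}. Throughout, $m=n-1\geq1$, and Hamiltonian vector fields are defined by $i_{X_H}\omega=dH$.

\subsection{Hamiltonian manifolds and sections}\label{SEC_ham}

\begin{definition}[Hamiltonian manifold]\hfill\\
A \emph{Hamiltonian manifold} is a closed oriented manifold $Y^{2m+1}$ with a closed two-form $\eta$ of rank $2m$. A \emph{homotopy} is a smooth family of such forms in a fixed cohomology class.
\end{definition}

Closed oriented hypersurfaces in symplectic manifolds are examples. A positive volume form $\mu$ determines a vector field $X$ by $i_X\mu=\eta^m$. Its flow is the \emph{characteristic flow}, and the normalized measure $\mu$ is the \emph{Liouville measure}. Another choice of $\mu$ gives a time change, which affects none of our statements.

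A \emph{transversal} is an embedded hypersurface in $Y$ transverse to $X$. It is symplectic. A \emph{section} is a compact transversal $\Sigma$, with smooth boundary, whose interior meets every orbit. By compactness, every orbit then meets the interior within bounded time in both directions. We write $P_\Sigma$ for the first return map.

\begin{lemma}[existence of sections]\label{LEM_sections}\hfill
\begin{enumerate}
\item Let $C\subset Y$ be a compact set containing no complete orbit. There is a section, disjoint from $C$, which is a disjoint union of arbitrarily small Darboux balls.
\item If $Y$ is connected, every section consisting of balls lies in the interior of a connected section of arbitrarily large volume.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness there are finitely many transversal balls outside $C$ whose interiors meet every orbit. We make them disjoint one at a time. Each point of the next ball can be slid slightly along its orbit off the balls already placed. So we may replace that ball by finitely many smaller ones covering it, slid by pairwise distinct times.

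For (2), add many parallel copies of one ball. The complement of the balls is connected. Join the balls by disjoint arcs nowhere tangent to $X$, thicken the arcs to transversal bands, and enlarge the result slightly.
\end{proof}

We use three standard facts. Here $\Ham(M)$ denotes the group of compactly supported Hamiltonian diffeomorphisms.
\begin{enumerate}[(F1)]
\item Let $Y$ be a hypersurface in a symplectic manifold and let $M\subset Y$ be the interior of a compact transversal. A short flow box starting at $M$ has a neighborhood $[0,1]_t\times(-\epsilon,\epsilon)_h\times M$ with symplectic form $dh\wedge dt+\omega$, in which $Y=\{h=0\}$.
\item Let $M$ be a connected symplectic manifold. Finitely many germs of symplectomorphisms, with distinct sources and distinct targets, are simultaneously induced by an element of $\Ham(M)$.
\item (Banyaga \cite{Ba}.) The group $\Ham(M)$ is generated by the groups $\Ham(B)$ of arbitrarily small Darboux balls $B$. The kernel of the Calabi homomorphism $\Ham(B)\to\R$ is simple.
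\end{enumerate}

\subsection{Piecewise symplectic maps}\label{SEC_piecewise}

Let $M$ be a symplectic $2m$-manifold without boundary. A subset is \emph{negligible} if it lies in a finite union of compact smooth hypersurfaces, possibly with boundary. A \emph{half-space} at $x$ is the germ of a set $\{f>0\}$ with $f(x)=0$ and $df(x)\neq0$.

\begin{definition}[tame sets and piecewise maps]\hfill\\
A relatively compact set $A\subset M$ is \emph{tame} if near each point it agrees, up to a negligible set, with a finite Boolean combination of half-spaces. A \emph{piecewise embedding} of $A$ consists of a finite partition into tame sets $A_i$ and symplectic embeddings $e_i$ of neighborhoods of their closures, such that the sets $e_i(A_i)$ have negligible overlaps.
\end{definition}

Tame sets and piecewise maps are always understood modulo negligible sets. Tame sets are preserved by unions, differences and piecewise embeddings, and piecewise embeddings can be composed and inverted. The piecewise bijections $A\to A$ of tame sets, extended by the identity, form a group $G(M)$.

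If $\vol A<\vol A'$, then $A$ embeds piecewise in $A'$. Indeed, tame sets are Jordan measurable. After cutting both sets into Darboux charts, we can cover $A$ by small congruent cubes and find at least as many disjoint such cubes in $A'$.

Given two, respectively three, piecewise embeddings of a tame set $A$ with disjoint images, the element of $G(M)$ which permutes the images cyclically is a \emph{swap}, respectively a \emph{three-cycle}, with base $A$. The three-cycles generate a normal subgroup $\Alt(M)$.

\begin{lemma}[return maps are piecewise symplectic]\hfill\\
For every section $\Sigma$, the map $P_\Sigma$ is a piecewise bijection of $\Sigma$.
\end{lemma}

\begin{proof}
View $\Sigma$ as a tame set in a slightly larger transversal. Follow $x\in\Sigma$ until it next meets the interior of $\Sigma$. On the way it meets $\Sigma$ finitely often, with holonomy germs $h_1,\dots,h_k$. For $x'$ near $x$, we have $P_\Sigma(x')=h_i(x')$ for the least $i$ with $h_i(x')\in\Sigma$. Each of these conditions either defines a half-space or always holds. Compactness completes the proof.
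\end{proof}

\subsection{The main results}\label{SEC_results}

We say that a hypersurface $Y$ is \emph{approximated} by hypersurfaces with some property if, for every $\epsilon>0$, a smooth isotopy of embeddings moving each point by less than $\epsilon$ carries $Y$ to a smooth hypersurface with that property.

\begin{theorem}[universality]\label{THM_universal}\hfill\\
Let $Y$ be a closed connected orientable hypersurface in a symplectic manifold of dimension $2n\geq4$. Let $Z$ be a non-empty Hamiltonian manifold of dimension $2n-1$. Then $Y$ is approximated by hypersurfaces $Y'$ for which there exist a section $D$ of $Z$, a symplectomorphism of $D$ onto a transversal in $Y'$, and an invariant set $K\subset Y'$, with the following properties.
\begin{enumerate}[(U1)]
\item $K$ is a finite union of $(2n-3)$-spheres, on which the orbits are Hopf circles.
\item In each time direction, every orbit of $Y'$ either converges to $K$ or meets $D$ infinitely often. The orbits which converge to $K$ form a null set.
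\item Outside a negligible subset of $D$, the first return map of $Y'$ to $D$ is defined and equals the first return map of $Z$.
\end{enumerate}
\end{theorem}

\begin{corollary}[prescribed measurable dynamics]\label{COR_kakutani}\hfill\\
With their Liouville measures, the flows on $Y'$ and $Z$ are special flows over the same transformation. In particular, $Y$ is approximated by hypersurfaces on which almost every orbit is closed, and also by ergodic hypersurfaces of positive metric entropy.
\end{corollary}

\begin{proof}
The first claim follows from (U2) and (U3). For the others, take $Z$ to be the round sphere or the unit cotangent bundle of a closed hyperbolic manifold, and use Abramov's formula.
\end{proof}

\begin{theorem}[three ergodic measures]\label{THM_three}\hfill\\
Every closed connected orientable hypersurface in a symplectic manifold of dimension $2n\geq4$ is approximated by hypersurfaces whose characteristic flow has exactly three ergodic invariant probability measures. These are the Liouville measure and the measures on two isotropic $(n-1)$-tori carrying minimal linear flows. The two tori are the only minimal sets, and the topological entropy is zero.
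\end{theorem}

For $n=2$ the tori are closed characteristics, and there are no others.

\section{Proof of universality}

\subsection{The index and its vanishing}

Any $g\in G(\R^{2m})$ can be conjugated by a three-cycle off the support of any other element. Hence $\Alt(\R^{2m})$ contains all commutators, and
\[
\mathcal Q:=G(\R^{2m})\big/\big\langle\Alt(\R^{2m}),\Ham(\R^{2m})\big\rangle
\]
is an abelian group.

A piecewise bijection $g$ of a tame set $A$, in any symplectic $2m$-manifold, has a class $[g]\in\mathcal Q$, obtained by embedding $A$ piecewise in $\R^{2m}$. The choice does not matter, since two embeddings differ by two swaps with a third, disjoint, copy.

Let $\sigma(A)\in\mathcal Q$ be the class of a swap with base $A$. Then $\sigma$ is additive, it is invariant under piecewise embeddings, and $2\sigma=0$. We define
\[
\ind(g):=[g]+\sigma(A).
\]

\begin{lemma}[induced maps]\label{LEM_induce}\hfill\\
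Let $g$ be a piecewise bijection of $A$. Let $A'\subset A$ be a tame set which every point enters within a bounded number of steps. Then the first return map $g'$ to $A'$ satisfies $\ind(g')=\ind(g)$.
\end{lemma}

\begin{proof}
Let $A_j\subset A'$ be the set with return time $j$. Then $A$ is the disjoint union of the towers $A_j,gA_j,\dots,g^{j-1}A_j$. We have $g=g'c$, where $c$ permutes each tower cyclically. Therefore $[c]=\sum_j(j-1)\sigma(A_j)=\sigma(A\setminus A')$, which gives the claim.
\end{proof}

For a Hamiltonian manifold we put $\ind(Y):=\ind(P_\Sigma)$. This does not depend on $\Sigma$. Indeed, given two sections, choose a third one disjoint from both and apply Lemma \ref{LEM_induce} to the unions. The index is additive under disjoint union.

\begin{lemma}[properties of the index]\label{LEM_index}\hfill
\begin{enumerate}
\item The index is invariant under homotopy.
\item Let $V_i\subset Y_i$, $i=1,2$, be compact domains. Suppose that collars around $\partial V_1$ and $\partial V_2$ are identified, preserving forms, orientations and sides. Then exchanging $V_1$ and $V_2$ does not change the index of $Y_1\sqcup Y_2$.
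\item A round sphere in $\R^{2n}$ has index zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Subdivide the homotopy and use a partition of unity. It then suffices to compare $\eta$ with $\eta+d\beta$, where $\beta$ is small and supported inside a flow box over a Darboux ball. Choose a section made of the entrance and exit of the box and of balls disjoint from the box. The return maps of $\eta+s\,d\beta$ are $P_\Sigma\phi_s$, where $\phi_s$ is a compactly supported symplectic isotopy of the entrance ball. This isotopy is Hamiltonian, so $[\phi_1]=0$.

(2) Choose disjoint transversal balls in the common collar, transverse to $\partial V_i$, such that every orbit through $\partial V_i$ meets their interiors in both directions before leaving the collar. Use these balls in both $Y_1$ and $Y_2$. Complete them to a section $\Sigma$ by balls which avoid the orbit segments just described. After the exchange, $\Sigma$ is again a section.

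Let $A^{\rm in}$ be the set of points of $\Sigma\cap Y_1$ which $P_\Sigma$ moves into $V_1$ from outside, and let $A^{\rm out}$ be the set which it moves out of $V_1$. The new return map is $P_\Sigma s$, where $s$ swaps $A^{\rm in}\sqcup A^{\rm out}$ with its copy in $Y_2$. Since $P_\Sigma$ maps $((\Sigma\cap V_1)\setminus A^{\rm out})\sqcup A^{\rm in}$ onto $\Sigma\cap V_1$, we have $\sigma(A^{\rm in})=\sigma(A^{\rm out})$. Hence $[s]=0$.

(3) Take a section of small balls. Remove from each ball the points whose orbit meets an earlier ball. The remaining tame set is piecewise symplectomorphic to $\CP^m$, and the induced map on it is the identity. So the index is $\sigma(\CP^m)$.

A non-trivial unitary involution of $\CP^m$ has a tame fundamental domain. To see this, partition $\CP^m$ into invariant tame sets, each contained in a pair of exchanged balls or in a linearizing chart, and use a half-space in each such chart. Thus $\CP^m$ consists of two congruent tame sets, and $\sigma(\CP^m)=0$.
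\end{proof}

\begin{proposition}[vanishing of the index]\label{PROP_vanish}\hfill\\
Every Hamiltonian manifold has index zero.
\end{proposition}

\begin{proof}
By Proposition \ref{PROP_filling} in the appendix, $Y$ is the top level of a Morse function $F$ on a compact manifold $W$ with $\partial W=Y$. This manifold carries a closed two-form which extends $\eta$, makes the regular levels Hamiltonian, and is symplectic near the critical points. By homotopy invariance, the index of a level is constant between critical values. We show that it does not jump.

Let $x$ be a critical point with value $c$. Let $\chi$ be a cutoff function equal to one near $x$ and supported in a small Darboux ball. For small $\epsilon$, the hypersurfaces $\{F=c\pm\epsilon\chi\}$ are homotopic to the levels $\{F=c\pm\epsilon\}$, and they coincide outside the ball. By Lemma \ref{LEM_index}(2), the jump at $x$ depends only on the germ of $F$ in a Darboux chart.

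For $0\leq k<2n$, modify $|z|^2$ in a small ball away from the origin, so as to create a cancelling pair of critical points of indices $k$ and $k+1$ with distinct values. Call the result $F_k$.

By the Morse lemma, two germs of the same index differ by a constant and an orientation preserving local diffeomorphism. The latter extends to a diffeomorphism $\psi$ of $\R^{2n}$ isotopic to the identity. Corresponding levels of $F_k$ and $F_k\circ\psi$ are isotopic in $\R^{2n}$, so they have equal index. Hence the jump is an element $q_k\in\mathcal Q$ depending only on the Morse index $k$.

Lemma \ref{LEM_index}(3) gives $q_0=0$. The levels of $F_k$ below and above the cancelling pair are round spheres, so $q_k+q_{k+1}=0$. Thus every $q_k$ vanishes.
\end{proof}

\subsection{Twists}

Let $H(z)=\pi|z|^2$ on $\R^{2m}$. Its flow $\phi_H^s$ has period one.

\begin{definition}[twist]\hfill\\
Consider a symplectically embedded ball $\{H\leq b\}$ in $M$. Let $\tau:[0,b]\to\R$ be the sum of a smooth function and a step function, and assume that $\tau$ vanishes near $b$. The map $z\mapsto\phi_H^{\tau(H(z))}(z)$, extended by the identity, is called a \emph{twist}.
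\end{definition}

In particular, rotating an embedded closed ball rigidly and fixing its complement is a twist.

\begin{proposition}[twists generate]\label{PROP_generate}\hfill\\
If $M$ is connected, then the subgroup $\mathcal G\subset G(M)$ generated by the twists contains $\Ham(M)$ and $\Alt(M)$.
\end{proposition}

\begin{proof}
The twists with smooth $\tau$ inside a Darboux ball $B$ generate a normal subgroup of $\Ham(B)$. This subgroup attains every Calabi value and contains a non-trivial element of Calabi invariant zero. By (F3), $\Ham(M)\subset\mathcal G$.

We will use the following identity twice. Let $g,h$ be piecewise bijections of $E,E'$, and put $S=E\cap E'$. Suppose that $g(S)\cap E'=\emptyset$ and $h(S)\cap E=\emptyset$. Then
\begin{equation}\label{EQ_comm}
ghg^{-1}h^{-1}\ \text{ is a three-cycle on }\ S,\ g(S),\ h(S).
\end{equation}
Indeed, let $s$ swap $S$ and $g(S)$ by means of $g$. Then $g=s$ on $E'$, so $ghg^{-1}=shs$. The commutator is therefore $s\cdot hsh^{-1}$, and $hsh^{-1}$ swaps $h(S)$ and $g(S)$.

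Fix $x\in M$ and symplectic germs $u,v$ at $x$ with $x,u(x),v(x)$ distinct. Add germs $u',v'$ with two further targets. By (F2), there is a ball $B\ni x$ whose five images are disjoint and can be permuted arbitrarily by $\Ham(M)$. Let $\mathcal A$ be the family of tame sets $A\Subset B$ for which the three-cycle on $A,uA,vA$ lies in $\mathcal G$. We claim that $\mathcal A$ contains every tame $A\Subset B$.

First, $\mathcal A$ is closed under intersections. To see this, apply (\ref{EQ_comm}) to the three-cycles on $A,uA,vA$ and on $A',u'A',v'A'$, and then permute the five balls. Three-cycles with disjoint bases multiply, so $\mathcal A$ is also closed under differences and unions.

Next consider a half-space at $z\in B$. By Darboux's theorem and (F2), it is the germ of an embedded closed ball $E\subset M$. In a Darboux chart where $E$ is a linear half-space, choose a small round ball $E'$ which touches $E$ only at $z$. Let $g$ and $h$ be the half-turns of $E$ and $E'$. Then $g(z)\notin E'$ and $h(z)\notin E$.

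Now enlarge $E'$ slightly about its center. The set $S=E\cap E'$ is as small as we wish, it agrees with the half-space near $z$, and (\ref{EQ_comm}) applies. The germs at $z$ of the two rotations do not depend on the enlargement. By (F2), a fixed element of $\Ham(M)$ conjugates the commutator, or its inverse, to the three-cycle on $S,uS,vS$. Thus $S\in\mathcal A$.

So every half-space in $B$ is represented by arbitrarily small members of $\mathcal A$. Combining two opposite half-spaces gives arbitrarily small neighborhoods of each point in $\mathcal A$. It follows that, for tame $A\Subset B$, each point has a neighborhood $O$ with $A\cap O\in\mathcal A$. A finite union proves the claim.

Finally, consider any three-cycle, given by embeddings $e_1,e_2,e_3$ of $A$. After subdividing, we may assume that these are smooth near the closure of $A$. At a point $a$ of the closure, choose germs $e_4,e_5$ whose targets differ from each other and from $e_1(a),e_2(a),e_3(a)$. By the claim, the three-cycles $(e_i,e_4,e_5)$, $i\le3$, lie in $\mathcal G$ over every tame subset of $A$ close to $a$. They generate the alternating group on the five copies, which contains $(e_1,e_2,e_3)$. Partitioning $A$ into finitely many such subsets completes the proof.
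\end{proof}

\subsection{Realizing a twist}\label{SEC_plug}

We work in a box as in (F1). A \emph{plug} is a hypersurface obtained from $\{h=0\}$ by an isotopy with compact support in the interior of the box. On a graph $h=G(t,x)$, the characteristics are spanned by $\partial_t+X_{G_t}$.

All our plugs use one profile. Let $t_1=\frac14$, $t_2=\frac34$, and let $d(t)$ be the distance from $t$ to $\{t_1,t_2\}$. For small $r>0$, choose a smooth non-decreasing function $\kappa$ with $\kappa(u)=u$ near zero and $\kappa(u)=1$ for $u\geq r^2$. For $w\geq0$, set
\begin{equation}\label{EQ_profile}
\Pi(t,y,w):=y\,\kappa\big(d(t)^2+y^2+w\big).
\end{equation}
This function is invariant under $t\mapsto1-t$, and it equals $y$ where $d(t)^2+y^2+w\geq r^2$. We have $\partial_y\Pi>0$ except where $d(t)=y=w=0$, and at those points $d\Pi=0$.

\begin{proposition}[twist plug]\label{PROP_plug}\hfill\\
For every twist $g$ of $M$ there is a plug, given by an arbitrarily $C^0$-small isotopy, with the following properties.
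\begin{enumerate}
\item It contains finitely many invariant $(2m-1)$-spheres with Hopf flows. Along every other orbit, $t$ is strictly increasing.
\item In each time direction, every orbit leaves the plug or converges to one of these spheres. The orbits which converge lie in finitely many hypersurfaces.
\item For $x$ outside a negligible set, the orbit entering at $x$ exits at $g(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The twist depends only on $\tau$ modulo integers, and this lets us make the height small. Fix an integer $N>\sup|\tau|$ and $b'<b$ with $\tau=0$ on $[b',b]$. Divide $[0,b']$ into short intervals. On each one, replace $\tau$ by $\tau+N$ on an initial part and by $\tau-N$ on the rest, so that the integral over the interval is zero.

Integrating gives an arbitrarily small continuous function $A$, which vanishes near $b$ and satisfies $A'-\tau\in\mathbb Z$. It is the sum of a smooth function and a piecewise linear function, with corners $c_1,\dots,c_k\in(0,b)$.

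Take $r$ small. Put $p(t,y)=c_j+\Pi(t,y-c_j,0)$ for $|y-c_j|\leq r$, and $p(t,y)=y$ elsewhere. Let $y(t,p)$ be the inverse function in the second variable. It is smooth except at the points $(t_i,c_j)$. For $f(t,y)$ smooth with compact support in $(0,1)\times[0,b)$, define
\[
I_f(p):=\int_0^1f\big(t,y(t,p)\big)\,dt.
\]
We construct a small function $f=f_0+f_1+f_2$ with $I_f=A$ and $\partial_yf(t_i,c_j)\neq0$.

Let $f_0$ be small and odd under $t\mapsto1-t$, with $\partial_yf_0(t_i,c_j)\neq0$. Then $I_{f_0}=0$.

To produce the corners, consider the solution $y_*(t,p)$ of $y(t^2+y^2)=p$. It is odd in $p$ and satisfies $y_*(\lambda t,\lambda^3p)=\lambda y_*(t,p)$. Therefore
\[
\int_\R y_*(t,p)^2\,dt=C|p|,\qquad 0<C<\infty.
\]
Away from the origin $y_*$ is smooth. Together with all its $p$-derivatives it is $O(t^{-2})$, locally uniformly in $p$. So inserting a cutoff which equals one near the origin changes this integral by a smooth function of $p$.

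Put $f_1=\sum_ja_j\chi_j(t,y)(y-c_j)^2$, where $\chi_j$ is a cutoff around $(t_1,c_j)$. We can choose the constants $a_j$, independently of the cutoffs, so that $A-I_{f_1}$ is smooth. Shrinking the cutoffs makes $f_1$ small.

Lastly, let $f_2(t,y)=\beta(t)\,(A-I_{f_1})(y)$, where $\beta$ is a fixed function of integral one supported near $t=\frac12$. Then $I_f=A$.

Over the ball, define the plug as the image of
\[
(t,z)\longmapsto\Big(t,\ f(t,H(z)),\ \sqrt{p(t,H(z))/H(z)}\;z\Big).
\]
This is an embedding, because $p$ is strictly increasing in $y$ and $\partial_yf\neq0$ wherever $\partial_yp=0$. Replacing $(f,p)$ by $(sf,(1-s)y+sp)$ gives the required small isotopy.

The plug is invariant under $\phi_H$, so $H$ is constant along its orbits. Over the points $(t_i,c_j)$, its tangent space is $\ker dH$. Hence the spheres over these points are invariant and carry Hopf flows.

Elsewhere the plug is the graph of $G=f(t,y(t,H))$, so $t$ increases. An orbit with $H=c_j$ converges to one of the spheres or leaves the box. Every other orbit crosses the box. Its holonomy is the flow of $H$ for the time $I_f'(H)=A'(H)$, and this is $g$.
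\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{THM_universal}]
Choose a section $D$ of $Z$ made of Darboux balls small enough to embed in a fixed transversal ball of $Y$. Embed them in distinct parallel copies of that ball, and complete them to a section $\Sigma\supset D$ of $Y$ consisting of balls. Write $P_Z$ for the return map of $Z$ to $D$.

Cut $\Sigma\setminus D$ into tame sets $A_1,\dots,A_N$ with piecewise embeddings $e_i:A_i\to D$. Define a piecewise bijection $T$ of $\Sigma$ as follows. A point $x\in D$ visits, in order, those points $e_i^{-1}(x)$ which are defined, and then it goes to $P_Z(x)$. By Lemma \ref{LEM_induce} and Proposition \ref{PROP_vanish},
\[
\ind(T)=\ind(Z)=0=\ind(P_\Sigma).
\]
Hence $g:=P_\Sigma^{-1}T$ satisfies $[g]=0$. Fix a piecewise embedding $e:\Sigma\to\R^{2m}$. For a sufficiently large ball $B\supset e(\Sigma)$ we can write
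\[
ege^{-1}=a\phi,\qquad a\in\Alt(B),\quad\phi\in\Ham(B).
\]

By Lemma \ref{LEM_sections}, $\Sigma$ lies in the interior $M$ of a connected section $\overline M$ with $\vol M>\vol B$. Then $e^{-1}$ extends to a piecewise embedding $j:B\to M$ whose image misses two small disjoint Darboux balls. Clearly $jaj^{-1}\in\Alt(M)$.

By (F3), write $\phi$ as a product of maps $\phi_i\in\Ham(B_i)$, where each ball $B_i$ is smaller than the two free balls. A three-cycle conjugates $j\phi_ij^{-1}$ to a Hamiltonian diffeomorphism of one of the free balls. Thus $g\in\langle\Alt(M),\Ham(M)\rangle$. By Proposition \ref{PROP_generate}, $g$ is a product of twists of $M$.

Take a short flow box starting at $\overline M$ and divide it into consecutive boxes, one for each twist. Insert the plugs of Proposition \ref{PROP_plug}. This gives a hypersurface $Y'$ as close to $Y$ as we wish. Let $K$ be the union of the invariant spheres. Then (U1) holds.

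Outside a negligible set, the return map of $Y'$ to $\overline M$ is
\begin{equation}\label{EQ_F}
\Phi=P_{\overline M}\circ g.
\end{equation}
Since $g$ preserves $\Sigma$ and is the identity outside it, $\Phi$ induces $P_\Sigma g=T$ on $\Sigma$. Hence it induces $P_Z$ on $D$, which proves (U3).

Call a point of $\overline M$ \emph{generic} if its orbit avoids all the negligible sets that occur above. Generic points have full measure, and they reach $D$ within a bounded number of iterates of $\Phi$.

A half-orbit which does not converge to $K$ leaves every plug that it enters. It therefore crosses $M$ infinitely often. Each finite segment of it is a limit of generic segments, and $D$ is compact, so it meets $D$ infinitely often. The orbits converging to $K$ lie in countably many hypersurfaces. This proves (U2).
\end{proof}

\section{Proof of the three measure theorem}

Let $Z=\T^{2n-1}$, with a constant two-form whose kernel is spanned by a vector with rationally independent components. Let $Y'$ be the hypersurface just constructed. We first determine its invariant measures, and then remove those on $K$.

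\begin{lemma}[measures outside the spheres]\label{LEM_bulk}\hfill\\
The Liouville measure of $Y'$ is ergodic and has zero entropy. Every other ergodic probability measure is supported in $K$.
\end{lemma}

\begin{proof}
The first claim follows from Corollary \ref{COR_kakutani}. Let $\nu$ be ergodic with $\nu(K)=0$. By Poincar\'e recurrence, $\nu$-almost no orbit converges to $K$. So $\nu$ is determined by the finite measure $\bar\nu$ which it induces on $M$. It suffices to show that $\bar\nu(N)=0$ for every compact null set $N\subset M$. Then $\nu$ is absolutely continuous, and hence equals the Liouville measure.

The map $\Phi$ in (\ref{EQ_F}) is a tower of bounded height $\ell$ over $P_Z$. Let $\pi$ send a generic point to its most recent position in $D$. This map is given by finitely many symplectic embeddings, which carry $N$ into a compact null set $N'\subset D$.

Fix $\epsilon>0$. The flow on $Z$ is uniquely ergodic and its return times to $D$ are bounded. Hence $N'$ has a neighborhood which contains at most $\epsilon L$ of any $L$ consecutive returns, once $L$ is large. It follows that $N$ has a neighborhood which every generic segment of at most $L$ iterates of $\Phi$ visits at most $\ell\epsilon L$ times.

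Now take any orbit segment of $Y'$ which meets $\overline M$ exactly $L$ times. Nearby generic segments meet $\overline M$ at most $L$ times, and they enter that neighborhood whenever the given segment meets $N$. So the segment meets $N$ at most $\ell\epsilon L$ times. The ergodic theorem gives $\bar\nu(N)=0$.
\end{proof}

The plug we now need is of the kind used in \cite{Ci,Ke}, with control on the time spent inside it. Every transversal $M$ contains a chart $\T^m\times\{|p|<\delta\}$ with form $dp\wedge d\theta$. Fix $\alpha\in\R^m$ with rationally independent components. Use linear coordinates $(y,\rho)\in\R\times\R^{m-1}$ on $p$-space, with $y=\alpha\cdot p$. Let $w(\rho)\geq0$ be smooth, with a small compact zero set $Q\ni0$.

\begin{lemma}[trap]\label{LEM_trap}\hfill\\
There is a plug, given by an arbitrarily $C^0$-small isotopy, with the following properties.
\begin{enumerate}
\item Its \emph{core}, the set of orbits which never leave it, consists of two copies of $\T^m\times Q$. The tori are isotropic and carry linear flows in the directions $\pm\alpha$.
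\item An orbit entering in $\{y=0,\ \rho\in Q\}$ converges to the core. Every other entering orbit exits at the point of $M$ at which it entered.
\item For $y=0$ and $\rho$ near $Q$, the crossing time is at least $c\,w(\rho)^{-1/2}$, with $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a small compactly supported function $f(t,y,\rho)$, odd under $t\mapsto1-t$, with $\partial_yf\neq0$ on $\{t_1,t_2\}\times\{0\}\times Q$. With $r$ small in (\ref{EQ_profile}), the plug is the image of
\[
(t,y,\rho,\theta)\longmapsto\big(t,\ f(t,y,\rho),\ \Pi(t,y,w(\rho)),\ \rho,\ \theta\big).
\]
As in Proposition \ref{PROP_plug}, this is an embedding, the ambient coordinates $p$ are conserved, and $t$ increases except where $\partial_y\Pi=0$. At those points the tangent space is the kernel of $d(\alpha\cdot p)$. This gives (1).

Over any $p$ outside $\{0\}\times Q$, the plug is a graph $h=G(t,p)$ with $G$ odd under $t\mapsto1-t$. Its holonomy is therefore trivial, which gives (2).

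On $\{y=0\}$ near the core, the speed $dt(X)$ is comparable to $\partial_y\Pi=d(t)^2+w(\rho)$. Integrating gives (3).
\end{proof}

Let us record the effect of a trap on invariant measures. Consider an ergodic probability measure of the new flow which is not supported in the core. By recurrence, almost every orbit crosses the trap whenever it enters. By (2), its transverse measure is a finite ergodic transverse measure of the old flow. Hence it comes from a unique ergodic measure of the old flow, and the crossing time must be integrable for the latter. The two Liouville measures correspond to each other in this way.

\begin{proof}[Proof of Theorem \ref{THM_three}]
We modify $Y'$ in three rounds. In each round we choose a connected section of the current hypersurface, with interior $M$, and insert finitely many traps in consecutive flow boxes over $M$. If $m=1$, then $K$ is a finite union of closed orbits and only the third round is needed.

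\emph{First round.} Take $Q$ to be a closed ball. Near any $z\in K\cap M$, the submanifold $K\cap M$ lies in a hypersurface of $M$. By Darboux's theorem and (F2), we can place the chart so that $\{y=0,\ \rho\in Q\}$ contains a neighborhood of $z$ in that hypersurface. The trap then catches all Hopf circles near the one through $z$. By compactness, finitely many traps catch all of them.

By Lemma \ref{LEM_bulk}, the ergodic measures are now the Liouville measure and the measures on the tori in finitely many compact families $\T^m\times Q$.

\emph{Second round.} Let $z\in M$ lie on a torus of such a family. Near $z$, a slight extension of the family meets $M$ in a symplectic submanifold of codimension two. The tori cut out a Lagrangian foliation of this submanifold. So there are Darboux coordinates
\[
(a,b,u,v)\in\R\times\R\times\R^{m-1}\times\R^{m-1},
\]
centered at $z$, in which the nearby tori are $\{a=b=0,\ u=\text{const}\}$. Their transverse measures have smooth positive densities in $v$.

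Now use a trap with $Q=\{0\}$ and $w(\rho)=e^{-1/|\rho|^2}$. The functions $a,v_1,\dots,v_{m-1}$ are independent and Poisson commute. By Darboux's theorem and (F2), we can therefore place the chart so that $y=a$ and $\rho=v$ near $z$. On each nearby torus the crossing time is at least $c\,e^{1/(2|v|^2)}$, which is not integrable. Hence the measures on these tori disappear.

By compactness, finitely many such traps remove the measures of all the families. What remains is the Liouville measure together with the measures on finitely many tori.

\emph{Third round.} Choose one point of $M$ on each remaining torus. By (F2), a single trap with $Q=\{0\}$ can be placed as in the second round at all these points simultaneously. For $m=1$ this just means that its circle $\{y=0\}$ passes through all of them. The measures on the old tori disappear, and the core of the new trap consists of two tori.

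The final hypersurface therefore has exactly three ergodic probability measures. Each of them has zero entropy; for the Liouville measure this follows from Lemma \ref{LEM_bulk} and Abramov's formula. By the variational principle, the topological entropy is zero. Every minimal set is the support of an ergodic measure. The support of the Liouville measure is the whole hypersurface, which is not minimal. So the two tori are the only minimal sets.
\end{proof}

\appendix

\section{Filling by Hamiltonian levels}

If $Y$ bounds a compact symplectic manifold, any Morse function on it will serve in the proof of Proposition \ref{PROP_vanish}. In general we use the following substitute.

\begin{proposition}[filling]\label{PROP_filling}\hfill\\
For every Hamiltonian manifold $(Y,\eta)$ there exist a compact oriented manifold $W$ with $\partial W=Y$, a Morse function $F$ on $W$, and a closed two-form $\Omega$ with $\Omega|_Y=\eta$, such that the following hold.
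\begin{enumerate}
\item The critical values of $F$ are distinct, and $Y$ is its regular top level.
\item $\Omega$ has rank $2m$ on $\ker dF$ at every regular point.
\item Near the critical points, $\Omega$ is symplectic and induces the orientation of $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a one-form $\lambda$ with $\lambda\wedge\eta^m>0$. Then $\eta+d(s\lambda)$ is symplectic on a collar of $Y$, which gives $\R\oplus TY$ a complex structure. The class $[\eta]$ is a real combination of integral classes, so it is pulled back by a map $Y\to(\CP^\infty)^k$. The complex bordism groups of this space vanish in odd degrees, by \cite{Mi} and the Atiyah--Hirzebruch spectral sequence. Thus $Y$ bounds a connected stably complex manifold $W$ over which $[\eta]$ extends.

Next we make $W$ almost complex. Since $\dim W=2n$, the stable complex structure comes from a complex bundle $E$ of rank $n$ which equals $TW$ over the boundary. There is a single integer obstruction to deforming the stable real isomorphism of $E$ and $TW$ to a genuine one, relative to the boundary. Up to sign, it is half the difference of their relative Euler numbers.

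Connected sum with the stably parallelizable manifolds $S^2\times S^{2n-2}$ and $S^1\times S^{2n-1}$ changes $\chi(W)$ by $2$ and $-2$ respectively. It does not change the Euler number of $E$. So we may assume that the obstruction vanishes. The collar form then extends to a non-degenerate two-form $\omega$ on $W$.

Choose $F$ as in (1), and a closed extension $\Omega_0$ of the collar form. After local changes, we may assume that $\Omega_0=\omega$ near the critical points as well. We look for a one-form $\beta$, vanishing near the boundary and the critical points, such that $\Omega_0+d\beta$ satisfies (2). This is an open first order differential relation, and $\omega-\Omega_0$ provides a formal solution.

Gromov's theorem states that an open ample relation satisfies the relative $h$-principle; see \cite[Theorem 18.4.1]{EM}. We check ampleness, following McDuff \cite{Mc}. On $V=\ker dF$, a principal subspace gives the forms $\zeta+\xi\wedge\gamma$, with $\zeta,\xi$ fixed and $\gamma$ arbitrary. The relation fails exactly when
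\[
\zeta^m+m\,\xi\wedge\gamma\wedge\zeta^{m-1}=0.
\]
This equation is affine in $\gamma$. If $\xi|_V=0$, its linear part vanishes. Otherwise its linear part has the rank of $\gamma\mapsto\gamma\wedge\zeta^{m-1}$ on $V\cap\ker\xi$. That rank is $2m$, $2$ or $0$, according as $\zeta$ has rank $2m$, $2m-2$ or less on this subspace.

The set where the relation fails is therefore empty, the whole principal subspace, or an affine subspace of codimension at least two. So the relation is ample, and we may take $\Omega=\Omega_0+d\beta$.
\end{proof}

\end{document}
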